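# Metric entropy and uniform regularity in elliptic homogenization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal N(\epsilon)$ be the covering number, in $L^\infty$, of the set of translates of an elliptic coefficient field, and let $\mathcal E=\int_0^\infty\log\mathcal N(\epsilon)\,d\epsilon$. We prove that $\mathcal E<\infty$ implies Lipschitz estimates up to the boundary, with constant $Ce^{C\mathcal E}$. It also implies Rellich estimates in Lipschitz domains for symmetric systems, and interior Lipschitz estimates for nonlinear equations. No assumption is made on frequencies, on scale separation, or on a rate of homogenization. Calderón–Zygmund estimates need only one finite covering number, so they hold for all uniformly almost periodic coefficients. For multiscale media we obtain the sharp continuity threshold and the sharp exponential dependence on the number of scales, and we allow infinitely many unseparated scales.

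## 1. Introduction

Let $d\ge2$, and let $A$ be a measurable field of linear maps on $\mathbb R^{m\times d}$ with
$$A(x)\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2,\qquad |A(x)\xi|\le\Lambda|\xi|\qquad(x\in\mathbb R^d).$$
We write systems in scalar notation. The norm $\|\cdot\|_{\underline L^p(E)}$ is the $L^p$ norm for normalized Lebesgue measure on $E$. Unless stated otherwise, constants depend only on $d,m,\Lambda$ and on the exponents and domain involved.

### Known results

For periodic Hölder coefficients, the operators $-\operatorname{div}A(x/\varepsilon)\nabla$ satisfy Lipschitz estimates [AL, KLS] uniformly in $\varepsilon$. If $A$ is symmetric, they also satisfy uniform Rellich estimates in Lipschitz domains [KS]. Beyond the periodic case, the best deterministic results I know are the following.

* **Finitely many frequencies.** Let $A(x)=\mathsf A(\lambda x)$, with $\mathsf A$ Hölder on $\mathbb T^N$ and $\lambda\in\mathbb R^{N\times d}$. This includes $\mathsf A(x/\varepsilon_1,\dots,x/\varepsilon_n)$. Niu and Zhuge [NZ2] proved $W^{1,p}$ estimates uniform in $\lambda$. Their Lipschitz conjecture [NZ1] was recently proved by Niu, Wang, Xu and Zhuge [NWXZ], using [NZ2] and Fourier analysis on $\mathbb T^N$. That paper proves the interior estimate and notes that it extends to systems and to the boundary.

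* **Infinitely many scales.** Consider
$$A(x)=\sum_{\ell\ge1}\mathsf A_\ell(x/\varepsilon_1,\dots,x/\varepsilon_\ell),\qquad \|\mathsf A_\ell\|_\infty,\ \|\nabla_{y_j}\mathsf A_\ell\|_\infty\le\beta_\ell,\tag{1.1}$$
with each $\mathsf A_\ell$ periodic. Shen, Xu and Zhuge [SXZ], who also allow a slow variable, proved Lipschitz estimates if $\sum\ell^{1+s}\beta_\ell<\infty$ for some $s>0$ and the scales are quantitatively separated.

* **Almost periodic coefficients.** Let $\varrho(R)=\sup_y\inf_{|z|\le R}\|A(\cdot+y)-A(\cdot+z)\|_\infty$. Hölder estimates hold for all uniformly almost periodic $A$ [S1]. Armstrong and Shen [ASh] proved Lipschitz and $W^{1,p}$ estimates when $\varrho(R)\lesssim(\log R)^{-s}$. Their Lipschitz estimates require $s>5/2$ for the Dirichlet problem and $s>3$ for the Neumann problem. Zhuge [Z] obtained Rellich estimates down to the microscale under conditions that give bounded correctors.

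### New results

Put $\rho(h)=\|A(\cdot+h)-A\|_\infty$. Let $\mathcal N(\epsilon)$ be the least number of closed $\epsilon$-balls needed to cover $\mathbb R^d$ in the pseudometric $\rho(x-y)$. Define
$$\mathcal E=\int_0^\infty\log\mathcal N(\epsilon)\,d\epsilon .$$
These quantities are the same for $A(x)$ and $A(x/\varepsilon)$. For integers $a\le b$ define also
$$\delta(a,b)=\sup_{|y|\le2^b}\ \inf_{|z|\le2^a}\rho(y-z),\qquad \delta_k=\delta(k-1,k),\qquad \mathcal L=\sum_{k\in\mathbb Z}\delta_k .$$
The triangle inequality gives $\delta(a,b)\le\sum_{a<k\le b}\delta_k$. Hence a dilation changes $\mathcal L$ by at most a factor $2$. Lemma 2.1 below shows that
$$\mathcal L\le6\,\mathcal E.\tag{1.2}$$

**Theorem A (Lipschitz estimates).** Suppose $\mathcal L<\infty$. Let $p>d$ and $0<\alpha<1$.

(a) If $u\in H^1(B_R)$ and $-\operatorname{div}A\nabla u=F$, then
$$\|\nabla u\|_{L^\infty(B_{R/2})}\le Ce^{C\mathcal L}\big(\|\nabla u\|_{\underline L^2(B_R)}+R\|F\|_{\underline L^p(B_R)}\big).$$

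(b) Let $\Omega$ be a bounded $C^{1,\alpha}$ domain. Let $u\in H^1(\Omega)$ solve the same equation, with $u=g$ or $\nu\cdot A\nabla u=g$ on $\partial\Omega$. Then
$$\|\nabla u\|_{L^\infty(\Omega)}\le Ce^{C\mathcal L}\big(\|F\|_{L^p(\Omega)}+\|g\|\big),$$
where $\|g\|$ is the norm in $C^{1,\alpha}(\partial\Omega)$ or $C^{\alpha}(\partial\Omega)$, respectively.

Write $\Omega(t)=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)<t\}$.

**Theorem B (Rellich estimates).** Suppose $A=A^*$ and $\mathcal L<\infty$. Let $\Omega$ be a bounded Lipschitz domain with connected boundary. If $u\in H^1(\Omega)$ and $\operatorname{div}A\nabla u=0$, then the three quantities
$$\|\nabla_{\rm tan}u\|^2_{L^2(\partial\Omega)},\qquad \|\nu\cdot A\nabla u\|^2_{L^2(\partial\Omega)},\qquad \sup_{t>0}\frac1t\int_{\Omega(t)}|\nabla u|^2$$
are comparable; if one is finite, all are. If $m=1$, the $L^2$ Dirichlet problem is solvable, with $\|u^*\|_{L^2(\partial\Omega)}\le C\|u\|_{L^2(\partial\Omega)}$ for the nontangential maximal function $u^*$. The constants depend only on $d,m,\Lambda$, the Lipschitz character of $\Omega$, and an upper bound for $\mathcal L$.

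**Theorem C (Calderón–Zygmund estimates).** Let $\Omega$ be a bounded $C^1$ domain and $1<p<\infty$. There is $\epsilon_0=\epsilon_0(d,m,\Lambda,p,\Omega)>0$ with the following property. If $\mathcal N(\epsilon_0)<\infty$ and $f\in L^2\cap L^p(\Omega)$, then the solution $u\in H_0^1(\Omega)$ of $-\operatorname{div}A\nabla u=\operatorname{div}f$ satisfies
$$\|\nabla u\|_{L^p(\Omega)}\le C\|f\|_{L^p(\Omega)}.$$
Here $C$ depends on $A$ only through $\Lambda$ and $\mathcal N(\epsilon_0)$.

For the nonlinear result, let $\mathbf a:\mathbb R^d\times\mathbb R^d\to\mathbb R^d$ be measurable in $x$, with $\mathbf a(x,0)=0$. Assume it is $\Lambda$-Lipschitz and $\Lambda^{-1}$-strongly monotone in $\xi$. Define $\mathcal E$ using
$$\rho(h)=\operatorname*{ess\,sup}_x\ \sup_{\xi\ne0}\frac{|\mathbf a(x+h,\xi)-\mathbf a(x,\xi)|}{|\xi|}.$$

**Theorem D (nonlinear equations).** Suppose $\mathcal E<\infty$. If $u\in H^1(B_R)$ is scalar and $\operatorname{div}\mathbf a(x,\nabla u)=0$, then
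$$\|\nabla u\|_{L^\infty(B_{R/2})}\le Ce^{C\mathcal E}\|\nabla u\|_{\underline L^2(B_R)}.$$

The next proposition connects these theorems with the three settings above.

**Proposition E.**

1. Let $A(x)=\mathsf A(\lambda x)$, where $\mathsf A$ has modulus of continuity $\omega$ for the sup metric on $\mathbb T^N$. Then $\mathcal E\le N\sum_{j\ge0}\omega(2^{-j})$ for every $\lambda$.
2. For (1.1), $\mathcal E\le C\sum_\ell\ell\log(\ell+1)\beta_\ell$ for every sequence $\varepsilon_j>0$.
3. In general, $\mathcal L\le\sum_{k\le0}\sup_{|h|\le2^k}\rho(h)+\sum_{k\ge0}\varrho(2^k)$.
4. For every concave modulus $\omega$ with $\sum_j\omega(2^{-j})=\infty$, some periodic $A$ with modulus $\omega$ has a solution that is not locally Lipschitz.
5. In part 1, with $\omega(t)=C_0t$ and suitable fixed $C_0,\Lambda$, the best constant in Theorem A(a) grows exponentially with $N$.

The earlier results are therefore improved as follows.

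* The Hölder hypothesis of [NWXZ] is replaced by the Dini condition, which is sharp. The constant is $C^N$, and exponential growth is unavoidable.
* The scale separation in [SXZ] is removed, under a weaker summability condition.
* The decay condition in [ASh] is relaxed to $\int_1^\infty\varrho(R)\,dR/R<\infty$, so any $s>1$ suffices.
* The Dirichlet estimate of [NZ2] holds for merely continuous $\mathsf A$. It also holds for every uniformly almost periodic $A$, since then all $\mathcal N(\epsilon)$ are finite by Bochner's criterion.
* Theorems B and D are, to my knowledge, new already for smooth coefficients with two arbitrary scales. (Parts 1 and 2 of Proposition E have the same proofs for $\mathbf a$.)

Sharpness refers to classes of coefficients. The condition $\mathcal E<\infty$ is not necessary for each individual $A$.

### Method

The proofs rest on two observations. First, each scale at which new translates of $A$ appear doubles a packing number (Lemma 2.1). Second, the homogenization error at scale $2^k$ is bounded *linearly* by the nearby $\delta_j$ (Proposition 3.1).

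The massive correctors we use, and their dyadic differences, come from [S1, AGK, SZ]. Scale-dependent effective matrices with summable, non-monotone errors also appear in [NWXZ]. The iteration in Section 4 follows [ASm, ASh, S2]. Section 6 uses the double averaging of [NZ2]. Section 7 adapts the idea of differencing along periods [MS].

## 2. The entropy lemma and examples

The following subset-sum argument is of the kind used for dissociated sets in harmonic analysis.

**Lemma 2.1.** Suppose $a_1<b_1<a_2<\dots<a_n<b_n$ are integers and $\delta(a_i,b_i)>2\epsilon$ for each $i$. Then $2^n\le\mathcal N(\epsilon)$. Consequently (1.2) holds.

*Proof.* Choose $|y_i|\le2^{b_i}$ such that $\rho(y_i-z)>2\epsilon$ whenever $|z|\le2^{a_i}$. Consider the $2^n$ sums $\sum_{i\in I}y_i$ with $I\subset\{1,\dots,n\}$.

Take two distinct sets, and let $i$ be the largest index in their symmetric difference. The two sums differ by $\pm(y_i-z)$, where $|z|\le\sum_{j<i}2^{b_j}\le2^{a_i}$. So the sums are pairwise more than $2\epsilon$ apart, and $2^n\le\mathcal N(\epsilon)$.

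Treating even and odd $k$ separately gives $\#\{k:\delta_k>2\epsilon\}\le2\log_2\mathcal N(\epsilon)$. Hence
$$\mathcal L=2\int_0^\infty\#\{k:\delta_k>2\epsilon\}\,d\epsilon\le\frac4{\log2}\,\mathcal E\le6\mathcal E.\qquad\square$$

*Proof of Proposition E.*

(1) Divide $\mathbb T^N$ into cubes of side $2^{-j}$. This gives $\mathcal N(\omega(2^{-j}))\le2^{jN}$ for $j\ge0$. Now sum by parts.

(2) Fix the first $2^n$ variables to precision $8^{-n}$. This gives $\log\mathcal N(\epsilon_n)\le Cn2^n$ for $n\ge0$, where
$$\epsilon_n=C4^{-n}\sum_\ell\beta_\ell+2\sum_{\ell>2^n}\beta_\ell .$$
Thus $\mathcal E\le C\sum_{n\ge1}n2^n\epsilon_{n-1}\le C\sum\ell\log(\ell+1)\beta_\ell$.

(3) For $k\le0$, take $z=0$ in the definition of $\delta_k$. For $k\ge1$, use $\delta_k\le\varrho(2^{k-1})$.

For (4) and (5) we use radial examples of Meyers type; compare [JMV]. Let $d=2$; in higher dimensions add dummy variables. Given $\beta:[0,\infty)\to[0,\frac12]$, let $A(x)$ have radial eigenvalue $(1-\beta(|x|))^{-1}$ and angular eigenvalue $1-\beta(|x|)$. In polar coordinates one checks that
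$$u(x)=x_1\exp\int_{|x|}^1\beta(t)\,\frac{dt}t$$
is a weak solution, with $|\nabla u|\le C|x|^{-1/2}$ in $B_1$. Below, $\beta$ vanishes for $t\ge\frac14$, and we extend $A$ periodically from $[-\frac12,\frac12]^2$.

(4) Take $\beta(t)=c\,\omega(t)(1-4t)_+$. By concavity, $A$ has modulus $\omega$ if $c$ is small. But $u(x)/x_1\to\infty$ as $x\to0$.

(5) Take $\beta(t)=\frac12\min\{2^nt,\,1,\,(2-8t)_+\}$. Then $\|\nabla u\|_{L^\infty(B_{1/8})}\ge c2^{n/2}$, while $\|\nabla u\|_{L^2(B_{1/4})}\le C$. With distances taken on $\mathbb T^2$,
$$|A(x)-A(x')|\le C\min\{1,2^n|x-x'|\}\le C\max_{0\le i<n}|2^ix-2^ix'|.$$
Extend each entry by McShane's theorem and project onto the convex set of admissible matrices. This gives $A(x)=\mathsf A(x,2x,\dots,2^{n-1}x)$, where $\mathsf A$ is elliptic and Lipschitz on $\mathbb T^{2n}$ with constants independent of $n$. The matching upper bound follows from (1) and Theorem A. $\square$

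## 3. Effective coefficients at every scale

This section assumes only ellipticity. For $\sigma\in(0,\frac12]$ put $e_k=\sum_j2^{-\sigma|j-k|}\delta_j$. Since $\delta_j\le2\Lambda$,
$$e_k\le C_\sigma,\qquad e_j\le2^{\sigma|j-k|}e_k,\qquad \sum_ke_k\le C_\sigma\mathcal L.\tag{3.1}$$

Let $\|f\|_k=\sup_x\|f\|_{\underline L^2(x+[0,2^k]^d)}$. These norms are translation invariant and nonincreasing in $k$. Fix an even mollifier $0\le\phi\in C_c^\infty(B_{1/8})$, and set $\phi_k=2^{-kd}\phi(2^{-k}\cdot)$.

We use the standard uniformly local energy estimate [SZ, Lemma 3.1]. For uniformly locally square integrable $f,g$, the equation
$$4^{-k}v-\operatorname{div}A\nabla v=\operatorname{div}f+2^{-k}g$$
has a unique solution that is uniformly locally in $H^1$. It satisfies
$$[v]_k:=2^{-k}\|v\|_k+\|\nabla v\|_k\le C(\|f\|_k+\|g\|_k).\tag{3.2}$$

**Proposition 3.1.** For each $k\in\mathbb Z$ there is a matrix field $\bar A_k$ with $\bar A_k\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$ and $|\bar A_k|\le C$, which is symmetric if $A$ is. There are also fields $\chi_k,\Phi_k\in H^1_{\rm loc}$ and $\kappa_k\in L^2_{\rm loc}$, linear in $\xi$ and with $\Phi_k$ skew-symmetric, such that
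$$A(\xi+\nabla\chi_k)=\bar A_k\xi+\operatorname{div}\Phi_k+\kappa_k .\tag{3.3}$$
For $|\xi|\le1$,
$$2^{-k}\|(\chi_k,\Phi_k)\|_k+\|\kappa_k\|_k+2^k\|\nabla\bar A_k\|_\infty+\|\bar A_{k+1}-\bar A_k\|_\infty\le Ce_k,\tag{3.4}$$
$$\|\nabla\chi_k\|_k\le C,\qquad\|\bar A_k(\cdot+h)-\bar A_k\|_\infty\le C\rho(h).\tag{3.5}$$
The constants depend only on $d,m,\Lambda$.

*Proof.* It suffices to take $\sigma=\frac12$, since $e_k$ increases as $\sigma$ decreases. Define
$$4^{-k}\chi_k=\operatorname{div}q_k,\qquad q_k=A(\xi+\nabla\chi_k),\qquad\bar q_k=(1-4^k\Delta)^{-1}q_k,\qquad (V_k)_{ij}=4^k\partial_i(\bar q_k)_j .$$
Then
$$4^{-k}V_k-\Delta V_k=\nabla q_k,\qquad\chi_k=(1-4^k\Delta)\operatorname{tr}V_k,\qquad (q_k)_i=(\bar q_k)_i-\partial_j(V_k)_{ji}.\tag{3.6}$$
Put $U_k=(\chi_k,V_k)$ and $\eta_k=2^{-k}\|U_k\|_k$.

*Step 1: energy bounds.* Apply (3.2) first to the equation for $\chi_k$ and then to the equation for $V_k$. This gives $[U_k]_k\le C$. Subtracting the translated equations gives, in the same way,
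$$[U_k(\cdot+h)-U_k]_k+\|(q_k,\bar q_k)(\cdot+h)-(q_k,\bar q_k)\|_k\le C\rho(h).\tag{3.7}$$

The difference $w=\chi_{k+1}-\chi_k$ solves $4^{-k-1}w-\operatorname{div}A\nabla w=\frac34\,4^{-k}\chi_k$. Similarly, $V_{k+1}-V_k$ solves an equation with right side $\nabla(q_{k+1}-q_k)+\frac34\,4^{-k}V_k$. Hence
$$[U_{k+1}-U_k]_{k+1}+\|q_{k+1}-q_k\|_{k+1}\le C\eta_k.\tag{3.8}$$

*Step 2: proof that $\eta_k\le Ce_k$.* Let $J\ge1$, and put
$$\delta'=\delta(k-J,k+J),\qquad T=2^{-J}\sum_{j=k-J}^k\eta_j .$$
The constants leading to (3.9) do not depend on $J$.

Write $U_k=U_{k-J}+\sum_{j=k-J}^{k-1}(U_{j+1}-U_j)$. For $|z|\le2^{k-J}$, (3.8) gives
$$\|U_k(\cdot+z)-U_k\|_k\le2\|U_{k-J}\|_k+|z|\sum_{j=k-J}^{k-1}\|\nabla(U_{j+1}-U_j)\|_k\le C2^kT.$$
Also $\|\bar q_k(\cdot+z)-\bar q_k\|_k\le|z|4^{-k}\|V_k\|_k\le\eta_k$.

Now let $|y|\le2^{k+J}$. Apply (3.7) with $h=y-z$ and take the infimum over $z$. We obtain
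$$\|U_k(\cdot+y)-U_k\|_k\le C2^k(\delta'+T),\qquad\|\bar q_k(\cdot+y)-\bar q_k\|_k\le C(\delta'+\eta_k).$$
The first bound gives $\|U_k-\phi_{k+J}*U_k\|_k\le C2^k(\delta'+T)$. The second, together with $\int\nabla\phi=0$, gives
$$\|\phi_{k+J}*V_k\|_k=4^k\|\nabla\phi_{k+J}*\bar q_k\|_k\le C2^{k-J}(\delta'+\eta_k).$$
By (3.6), $\|\phi_{k+J}*\chi_k\|_k\le C\|\phi_{k+J}*V_k\|_k+C4^{-J}\|V_k\|_k$. Adding these estimates,
$$\eta_k\le C_0\sum_{|j-k|\le J}\delta_j+C_02^{-J}\sum_{j=k-J}^k\eta_j.\tag{3.9}$$

Fix $k_0$ and let $S=\sup_k2^{-|k-k_0|/2}\eta_k$, which is finite by Step 1. From (3.9),
$$S\le C_02^{J/2}e_{k_0}+C_0(J+1)2^{-J/2}S.$$
Choose $J$ so that the last coefficient is at most $\frac12$. Then $\eta_{k_0}\le S\le Ce_{k_0}$.

*Step 3: the decomposition.* Set
$$\bar A_k\xi=\phi_k*q_k,\qquad(\Phi_k)_{ij}=(V_k)_{ij}-(V_k)_{ji},\qquad\kappa_k=\bar q_k-\bar A_k\xi-\nabla\operatorname{tr}V_k .$$
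Since $\partial_j(V_k)_{ij}=\partial_i\operatorname{tr}V_k$, identity (3.3) follows from (3.6). By (3.6) and (3.2), $\|\nabla\operatorname{tr}V_k\|_k\le C\eta_k$.

Next use the last identity in (3.6), the bound $2^k\|\nabla\bar q_k\|_k\le\eta_k$, and Poincaré's inequality. They give
$$\|\bar q_k-\phi_k*q_k\|_k+2^k\|\nabla\phi_k*q_k\|_\infty+\|(\phi_{k+1}-\phi_k)*q_k\|_\infty\le C\eta_k .$$
With (3.8) this proves (3.4). Step 1 proves (3.5) and $|\bar A_k|\le C$.

*Step 4: ellipticity and symmetry.* Let $\chi'_k$ correspond to $\xi'$, where $|\xi|=|\xi'|=1$. Then
$$\phi_k*(q_k\cdot\nabla\chi_k')=\operatorname{div}\phi_k*(q_k\chi_k')-4^{-k}\phi_k*(\chi_k\chi_k')=O(e_k).$$
Therefore
$$\bar A_k\xi\cdot\xi'=\phi_k*\big(A(\xi+\nabla\chi_k)\cdot(\xi'+\nabla\chi'_k)\big)+O(e_k).$$
The main term is symmetric if $A$ is. For $\xi'=\xi$, Jensen's inequality bounds it below by $\Lambda^{-1}|\xi+\nabla\phi_k*\chi_k|^2\ge\Lambda^{-1}-Ce_k$.

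So $\bar A_k(x)$ lies within $Ce_k$ of the closed convex set of $\Lambda^{-1}$-coercive matrices (symmetric ones, if $A=A^*$). Replace it by its nearest-point projection onto this set, and absorb the difference into $\kappa_k$. The projection is Lipschitz, so all the bounds persist. $\square$

The field $A^*$ has the same $\rho$ as $A$. Let $\hat A_k$ be the adjoint of the field that Proposition 3.1 assigns to $A^*$.

**Lemma 3.2.** Let $f\in H^1(\mathbb R^d)$ be a compactly supported vector field, and let $W$ be the open $2^{k-2}$-neighbourhood of its support. If $u\in H^1(W)$ and $\operatorname{div}A\nabla u=0$, then
$$\Big|\int(A-\hat A_k)\nabla u\cdot f\Big|\le Ce_k\|\nabla u\|_{L^2(W)}\big(\|f\|_{L^2}+2^k\|\nabla f\|_{L^2}\big).$$

*Proof.* Let $j\le k$, $B(x,2^{j-3})\subset W$, and $\varphi=\phi_j(x-\cdot)$. Take the fields in (3.3) for $A^*$ at scale $j$, and test the equation for $u$ with $\varphi\chi_j$. This gives
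$$\int\varphi\,(A-\hat A_j)\nabla u\cdot\xi=\int\chi_jA\nabla u\cdot\nabla\varphi+\int\varphi\,\nabla u\cdot(\operatorname{div}\Phi_j+\kappa_j).$$
By skew-symmetry, $\int\varphi\nabla u\cdot\operatorname{div}\Phi_j=-\int\nabla u\cdot\Phi_j\nabla\varphi$.

Put $Q=1_W(A-\hat A_k)\nabla u$. By (3.4) and (3.1),
$$|\phi_j*Q(x)|\le C\sum_{i=j}^ke_i\,\|\nabla u\|_{\underline L^2(B(x,2^{j-3}))}\le C2^{3(k-j)/4}e_k\|\nabla u\|_{\underline L^2(B(x,2^{j-3}))}.$$
Now pair $Q$ with the telescoping sum
$$f=\phi_k*\phi_k*f+\sum_{j\le k}(\phi_{j-1}+\phi_j)*(\phi_{j-1}-\phi_j)*f,$$
moving the first convolution in each term onto $Q$. Since $\|(\phi_{j-1}-\phi_j)*f\|_{L^2}\le C2^j\|\nabla f\|_{L^2}$, the resulting series converges and gives the claim. $\square$

### Gluing the effective fields in a domain

Let $D$ be a bounded Lipschitz domain, and put
$$L_k=\{x\in D:2^{k-2}<\operatorname{dist}(x,\partial D)<2^{k+2}\}.$$
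Let $\theta_k$ be the function of $\operatorname{dist}(x,\partial D)$ that equals $1$ at $2^k$, vanishes at all other powers of $2$, and is linear in between. Then $\sum\theta_k=1$ on $D$. Set
$$\tilde A=\sum_k\theta_k\hat A_k .$$
This field is uniformly elliptic, and symmetric if $A$ is. By (3.4), $|\nabla\tilde A|\le C2^{-k}e_k$ on $L_k$.

Let $u,v\in H^1(D)$, with $\operatorname{div}A\nabla u=0$ and $-\operatorname{div}A'\nabla v=G\in L^2(D)$. Here $A'$ is either $\tilde A$ or a constant matrix with the same ellipticity bounds. Apply Lemma 3.2 to $f=\theta_k\nabla v$, use the interior $H^2$ estimate for $v$, and sum over $k$. We get
$$\Big|\int_D(A-\tilde A)\nabla u\cdot\nabla v\Big|\le C\sum_ke_k\|\nabla u\|_{L^2(L_k)}\big(\|\nabla v\|_{L^2(L_k)}+2^k\|G\|_{L^2(L_k)}\big).\tag{3.10}$$

Suppose also that $v$ has zero Dirichlet or zero conormal data. Meyers' estimate on boundary balls of radius comparable to $t$, followed by Hölder's inequality, gives
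$$\|\nabla v\|_{L^2(D(s))}\le C(s/t)^\gamma\big(\|\nabla v\|_{L^2(D)}+t\|G\|_{L^2(D)}\big),\qquad0<s\le t\le\operatorname{diam}D.\tag{3.11}$$
The exponent $\gamma\in(0,\frac12)$ depends only on $d,m,\Lambda$ and the Lipschitz character of $D$.

In Sections 4 and 5 we fix $\sigma=\gamma/2$. There, $\mathcal H$ denotes $H_0^1(D)$ in the Dirichlet case and the mean-zero subspace of $H^1(D)$ in the Neumann case.

## 4. Proof of Theorem A

**Lemma 4.1.** Let $D$ be a Lipschitz domain of diameter comparable to $2^k$. Let $x_0\in\overline D$ and $A_0=\hat A_k(x_0)$. Suppose $u\in H^1(D)$ and $-\operatorname{div}A\nabla u=F$. Define $\bar u\in u+\mathcal H$ by
$$\int_DA_0\nabla\bar u\cdot\nabla\varphi=\int_DA\nabla u\cdot\nabla\varphi\qquad(\varphi\in\mathcal H).$$
Then
$$2^{-k}\|u-\bar u\|_{L^2(D)}\le C\big(e_k\|\nabla u\|_{L^2(D)}+2^k\|F\|_{L^2(D)}\big).$$

*Proof.* Rescale so that $k=0$. Put $G=u-\bar u$, and let $v\in\mathcal H$ solve $\int A_0\nabla\varphi\cdot\nabla v=\int G\varphi$ for all $\varphi\in\mathcal H$. Then
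$$\|G\|^2_{L^2}=\int_D(A_0-A)\nabla u\cdot\nabla v .$$
Write $u=u_1+u_2$, where $\operatorname{div}A\nabla u_1=0$, $u_2\in H_0^1(D)$ and $\|\nabla u_2\|_{L^2}\le C\|F\|_{L^2}$. The term with $u_2$ is at most $C\|F\|_{L^2}\|G\|_{L^2}$.

The layer $L_j$ is empty unless $j\le C$. On it, $e_j+|\tilde A-A_0|\le C2^{-\sigma j}e_0$. By (3.11), $\|\nabla v\|_{L^2(L_j)}\le C2^{\gamma j}\|G\|_{L^2}$. Thus (3.10) bounds the term with $u_1$ by
$$Ce_0\sum_{j\le C}2^{(\gamma-\sigma)j}\,\|\nabla u_1\|_{L^2}\|G\|_{L^2}.\qquad\square$$

To prove Theorem A, we may assume $\alpha\le1-d/p$. We treat two cases together.

* *Interior case.* The equation holds in $\Omega=B(x_0,1)$. Put $r_0=1$ and $\Gamma=\|F\|_{L^p}$.
* *Boundary case.* We are in the setting of (b), with $x_0\in\partial\Omega$. Let $r_0$ be a small dyadic number depending on $\Omega$, and put $\Gamma=\|F\|_{L^p}+\|g\|$.

In both cases the sets $\Omega_r=\Omega\cap B(x_0,r)$, $r\le r_0$, have uniformly bounded Lipschitz character. We claim that
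$$\sup_{r\le r_0}\|\nabla u\|_{\underline L^2(\Omega_r)}\le Ce^{C\mathcal L}\big(\|\nabla u\|_{\underline L^2(\Omega_{r_0})}+\Gamma\big).\tag{4.1}$$

Let $\theta\le\frac14$ be dyadic. Write $r_n=\theta^nr_0=2^{k_n}$, and put $A_n=\hat A_{k_n}(x_0)$ and $\beta_n=e_{k_n}+r_n^\alpha$. Call an affine function $P$ *$n$-admissible* as follows:

* in the interior case, always;
* in the Dirichlet case, if $P-g$ and its tangential gradient vanish at $x_0$;
* in the Neumann case, if $\nu(x_0)\cdot A_n\nabla P=g(x_0)$.

We construct $n$-admissible functions $P_n$ inductively, and set
$$H_n=r_n^{-1}\|u-P_n\|_{\underline L^2(\Omega_{r_n})},\qquad X_n=H_n+|\nabla P_n|+\Gamma .$$
By Poincaré's inequality we can choose $P_0$ with $X_0\le C(\|\nabla u\|_{\underline L^2(\Omega_{r_0})}+\Gamma)$.

Suppose $P_n$ is given. Caccioppoli's inequality yields
$$\|\nabla u\|_{\underline L^2(\Omega_{r_n/2})}\le CX_n.\tag{4.2}$$
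Lemma 4.1 gives a solution $\bar u$ of $-\operatorname{div}A_n\nabla\bar u=F$ in $\Omega_{r_n/2}$ with
$$r_n^{-1}\|u-\bar u\|_{\underline L^2(\Omega_{r_n/2})}\le C\beta_nX_n .$$

In the boundary case, the data of $\bar u-P_n$ on $\partial\Omega\cap B(x_0,r_n/2)$ are $g-P_n$ or $g-\nu\cdot A_n\nabla P_n$. By admissibility, their rescaled $C^{1,\alpha}$ or $C^\alpha$ norm is at most $Cr_n^\alpha X_n$. So, in all cases, Schauder estimates for constant coefficients give
$$|\nabla\bar u(x_0)-\nabla P_n|+r_n^\alpha[\nabla\bar u]_{C^\alpha(\Omega_{r_n/4})}\le C(H_n+\beta_nX_n).$$

Let $P_{n+1}$ be the first-order Taylor polynomial of $\bar u$ at $x_0$, which is $n$-admissible. In the Neumann case, add a multiple of $(x-x_0)\cdot\nu(x_0)$ to make it $(n+1)$-admissible. By ellipticity, this changes the gradient by at most $C|A_{n+1}-A_n|X_n\le C_\theta\beta_nX_n$. We obtain
$$H_{n+1}\le C_1\theta^\alpha H_n+C_\theta\beta_nX_n,\qquad|\nabla P_{n+1}|\le|\nabla P_n|+C_1H_n+C_\theta\beta_nX_n,$$
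with $C_1\ge1$ independent of $\theta$.

Fix $\theta$ so that $C_1\theta^\alpha\le\frac12$. Then $Y_n=2C_1H_n+|\nabla P_n|+\Gamma$ satisfies
$$Y_{n+1}\le(1+C\beta_n)Y_n .$$
Since $\sum\beta_n\le C(1+\mathcal L)$, this and (4.2) prove (4.1).

Part (a) follows from the interior case by rescaling and Lebesgue differentiation. For (b), let $x\in\Omega$ and $t=\operatorname{dist}(x,\partial\Omega)$, and apply (a) in $B(x,t)$. If $t$ is small, bound the resulting average by (4.1) at a nearest boundary point. The global energy estimate finishes the proof. $\square$

## 5. Proof of Theorem B

Normalize $\operatorname{diam}\Omega\approx1$. Write $\Sigma=\partial\Omega$, and take $D=\Omega$ in Section 3. In this section constants may depend on $\mathcal L$.

### Step 1: a layer estimate for $\tilde A$

Suppose $v\in H^1(\Omega)$ and $\operatorname{div}\tilde A\nabla v=0$ in $\Omega(s)$, where $s\le\operatorname{diam}\Omega$. Let $\Gamma_v$ be either $\|\nabla_{\rm tan}v\|_{L^2(\Sigma)}$ or $\|\nu\cdot\tilde A\nabla v\|_{L^2(\Sigma)}$. We claim that
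$$\frac1t\int_{\Omega(t)}|\nabla v|^2\le C\Gamma_v^2+\frac Cs\int_\Omega|\nabla v|^2\qquad(t>0).\tag{5.1}$$

Choose a smooth vector field $X$ that points into $\Omega$ and is uniformly transversal to $\Sigma$. For small $s_0$, the map $(z,t)\mapsto z+tX(z)$ is a bi-Lipschitz parametrization of a collar of $\Sigma$ by $\Sigma\times[0,s_0]$. The coordinate $t$ is comparable to the distance to $\Sigma$.

Pull the energy back to the cylinders $Z_s=\Sigma\times(0,s)$, with product measure and $\nabla=(\nabla_{\rm tan},\partial_t)$. Its coefficient $K$ is symmetric and uniformly elliptic. The differential of the parametrization is affine in $t$, so
$$|\partial_tK|\le\beta(t)/t,\qquad\text{where }\beta(t)=C(e_k+t)\text{ for }2^k\le t<2^{k+1}.$$
By (3.1), $\beta(r)\le C(t/r)^{1/2}\beta(t)$ for $r\le t$, and $\sum_{2^k\le s_0}\beta(2^k)\le C$.

After decreasing $s$ by a bounded factor, we may assume that $s\le s_0$ is dyadic and that $v$ solves the equation in $Z_s$. For $0<h\le s/2$, let
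$$\tau(z,t)=\big(z,\ h+(1-h/s)t\big).$$
This maps $Z_s$ onto $Z'=\Sigma\times(h,s)$. Define $K_h$ on $Z'$ by the change of variables
$$\int_{Z_s}K\nabla(w\circ\tau)\cdot\nabla(w\circ\tau)=\int_{Z'}K_h\nabla w\cdot\nabla w .$$
Then, on $Z'$,
$$|K_h-K|+|K_h^{-1}-K^{-1}|\le C\mu_h(t),\qquad\mu_h(t)=\frac hs+\int_{t-h}^t\beta(r)\frac{dr}r .$$
Put $I=\int_{Z_s}K\nabla v\cdot\nabla v$.

*Conormal data $g$.* The function $v$ minimizes $\int_{Z_s}K\nabla w\cdot\nabla w-2\int_\Sigma g\,w(\cdot,0)$ among functions with the same trace at $t=s$. Comparing with $v\circ\tau$ gives
$$I\le\int_{Z'}K_h\nabla v\cdot\nabla v+2\int_\Sigma g\,\big(v(\cdot,0)-v(\cdot,h)\big).$$

*Dirichlet data $g$.* Let $w=g(z)$ on $Z_h$ and $w=v\circ\tau^{-1}$ on $Z'$. Then $w-v\in H_0^1(Z_s)$, so $I=\int_{Z_s}q\cdot\nabla w$, where $q=K\nabla v$. On $Z'$, use
$$2q\cdot\nabla w\le K_h^{-1}q\cdot q+K_h\nabla w\cdot\nabla w .$$
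The last term integrates to $I$. Hence
$$I\le\int_{Z'}K_h^{-1}q\cdot q+2\int_{Z_h}q\cdot\nabla_{\rm tan}g .$$

In both cases the term containing $g$ is at most $Ch^{1/2}\Gamma_v\|\nabla v\|_{L^2(Z_h)}$. Subtracting the energy on $Z'$ and absorbing, we get
$$\int_{Z_h}|\nabla v|^2\le Ch\Gamma_v^2+C\int_{Z'}\mu_h(t)|\nabla v|^2.\tag{5.2}$$

Average (5.2) over $h\in[h_0,2h_0]$, where $h_0\le s/4$ is dyadic. For $t>h_0$,
$$\frac1{h_0}\int_{h_0}^{2h_0}1_{\{h<t\}}\int_{t-h}^t\beta(r)\frac{dr}r\,dh\le Ch_0\frac{\beta(t)}t .$$
This is immediate if $t\ge4h_0$. Otherwise, Fubini's theorem bounds the left side by $h_0^{-1}\int_0^t\beta\le C\beta(t)$.

Therefore $\Psi(h)=h^{-1}\int_{Z_h}|\nabla v|^2$ satisfies
$$\Psi(h_0)\le C\Gamma_v^2+C\Psi(s)+C\sum_{h_0<2^k\le s}\beta(2^k)\Psi(2^k).$$
Only larger scales appear on the right, so the discrete Gronwall inequality gives (5.1).

### Step 2: transfer to $A$

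Let $\Gamma$ be $\|\nabla_{\rm tan}u\|_{L^2(\Sigma)}$ or $\|\nu\cdot A\nabla u\|_{L^2(\Sigma)}$, assumed finite, and choose $\mathcal H$ accordingly. Let $u_0=u-w$, with $w\in\mathcal H$, solve $\operatorname{div}\tilde A\nabla u_0=0$ with the same Dirichlet or conormal data as $u$. For all $\varphi\in\mathcal H$,
$$\int\tilde A\nabla w\cdot\nabla\varphi=\int(\tilde A-A)\nabla u\cdot\nabla\varphi,\qquad\int A\nabla w\cdot\nabla\varphi=\int(\tilde A-A)\nabla u_0\cdot\nabla\varphi.\tag{5.3}$$
The energy estimate and (5.1) give $\|\nabla u\|_{L^2(\Omega)}\le C\Gamma$ and $\|\nabla u_0\|_{L^2(\Omega(t))}\le Ct^{1/2}\Gamma$.

Put $N_k=2^{-k/2}\|\nabla u\|_{L^2(\Omega(2^k))}$. We must show that $N_k\le C\Gamma$, and we may assume that $t=2^k$ is small.

Cover $\Omega(t)$ by balls $B(z_i,2t)$, where the points $z_i\in\Sigma$ are $t$-separated. Let $D_i\supset\Omega\cap B(z_i,4t)$ be the intersection of $\Omega$ with a coordinate cylinder of size $Ct$. Let $c_i=0$ in the Dirichlet case, and let $c_i$ be the mean of $w$ over $D_i$ in the Neumann case. Caccioppoli's inequality for the second equation in (5.3) gives
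$$N_k\le C\Gamma+Ct^{-1/2}S,\qquad S^2=t^{-2}\sum_i\|w-c_i\|_{L^2(D_i)}^2.\tag{5.4}$$

We estimate $S$ by duality. Assume $S>0$, and set $G=S^{-1}t^{-2}\sum_i(w-c_i)1_{D_i}$. Then $\int Gw=S$ and $t\|G\|_{L^2}\le C$. By Poincaré's inequality,
$$\Big|\int G\varphi\Big|\le C\|\nabla\varphi\|_{L^2(\Omega(Ct))}\qquad(\varphi\in\mathcal H).$$
Let $v\in\mathcal H$ solve $\int\tilde A\nabla v\cdot\nabla\varphi=\int G\varphi$ for all $\varphi\in\mathcal H$. Then $\|\nabla v\|_{L^2}\le C$, and we claim that
$$\|\nabla v\|_{L^2(L_j)}+2^j\|G\|_{L^2(L_j)}\le\begin{cases}C2^{\gamma(j-k)},&j\le k,\\ C2^{(k-j)/2},&j>k.\end{cases}\tag{5.5}$$

The bounds for $G$ hold because $G$ vanishes outside $\Omega(Ct)$. For $j\le k$, the bound for $\nabla v$ follows from (3.11).

For $j>k$, let $f=1_{L_j}\nabla v$, and let $\zeta\in\mathcal H$ solve $\int\tilde A\nabla\zeta\cdot\nabla\varphi=\int f\cdot\nabla\varphi$. Then $\zeta$ solves the homogeneous equation in $\Omega(2^{j-2})$, with zero data on $\Sigma$. By (5.1),
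$$\|f\|_{L^2}^2=\int G\zeta\le C\|\nabla\zeta\|_{L^2(\Omega(Ct))}\le C2^{(k-j)/2}\|f\|_{L^2}.$$
This proves (5.5).

By (5.3), $S=\int(\tilde A-A)\nabla u\cdot\nabla v$. Insert (5.5) into (3.10). Bound $\|\nabla u\|_{L^2(L_j)}$ by $C2^{k/2}N_{k+2}$ for $j\le k$, and by $C2^{j/2}N_{j+2}$ for $j>k$. Since $\sum_{j\le k}2^{\gamma(j-k)}e_j\le Ce_k$, (5.4) becomes
$$N_k\le C\Gamma+C\sum_{k\le j\le C}e_jN_{j+2}.$$
Gronwall's inequality gives $\sup_kN_k\le C\Gamma$.

### Step 3: the reverse inequalities

Suppose $N=\sup_kN_k<\infty$, and use collar coordinates $(z,r)$. The averages $t^{-1}\int_0^tu(\cdot,r)\,dr$ converge to the trace of $u$ in $L^2(\Sigma)$. Their tangential gradients have $L^2$ norm at most $CN$. Hence $\|\nabla_{\rm tan}u\|_{L^2}\le CN$.

For Lipschitz $\varphi$ on $\Sigma$, test the equation with $\varphi(z)(1-r/t)_+$. This gives
$$|\langle\nu\cdot A\nabla u,\varphi\rangle|\le CN\big(\|\varphi\|_{L^2}+t\|\nabla_{\rm tan}\varphi\|_{L^2}\big).$$
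Letting $t\to0$ gives $\|\nu\cdot A\nabla u\|_{L^2}\le CN$.

### Step 4: the scalar Dirichlet problem

Let $m=1$. Let $\mathcal G$ and $\varpi$ be the Green function and elliptic measure with a fixed interior pole. Let $D_r$ be the intersection of $\Omega$ with a small coordinate cylinder centred on $\Sigma$, and let $\Delta_r=\partial D_r\cap\Sigma$.

By Fubini's theorem, there is $r'\in(r,2r)$ with
$$\int_{\partial D_{r'}}|\nabla_{\rm tan}\mathcal G|^2\le Cr^{-1}\int_{D_{2r}}|\nabla\mathcal G|^2 .$$
Apply the estimates already proved in $D_{r'}$, and then Caccioppoli's inequality. It follows that $\varpi$ has density $P=-\nu\cdot A\nabla\mathcal G$ on $\Delta_r$, and
$$\int_{\Delta_r}P^2\le Cr^{-3}\int_{D_{3r}}\mathcal G^2\le Cr^{1-d}\varpi(\Delta_r)^2 .$$
The last step uses the standard bound $\mathcal G\le Cr^{2-d}\varpi(\Delta_r)$ on $D_{3r}$ [K, Chapter 1].

Thus $P$ satisfies the reverse Hölder inequality with exponent $2$. This is equivalent to solvability of the $L^2$ Dirichlet problem with the stated estimate [K, Section 1.7]. $\square$

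## 6. Proof of Theorem C

Write $M_tf(x)=\|f\|_{\underline L^2(B(x,t))}$. We use Shen's real-variable lemma [S3, Theorem 2.1 and Remark 2.4], as stated in [NZ2, Theorem 4.2].

**Real-variable lemma.** Let $2<p<p_0$, $\mathcal F\in L^2(4B_0)$, $G\in L^p(4B_0)$ and $0\le t'<\frac14\operatorname{diam}B_0$. Suppose that for each ball $B\subset2B_0$ with $t'<\operatorname{diam}B\le\frac14\operatorname{diam}B_0$ we have $|\mathcal F|\le F_B+R_B$ on $2B$, where
$$\|R_B\|_{\underline L^{p_0}(2B)}\le C_1\big(\|\mathcal F\|_{\underline L^2(4B)}+G_B\big),\qquad\|F_B\|_{\underline L^2(2B)}\le\eta\|\mathcal F\|_{\underline L^2(4B)}+C_1G_B,$$
and $G_B=\sup_{B\subset B'\subset4B_0}\|G\|_{\underline L^2(B')}$. If $\eta<\eta_0(d,p,p_0,C_1)$, then
$$\|M_{t'}\mathcal F\|_{\underline L^p(B_0)}\le C\big(\|\mathcal F\|_{\underline L^2(4B_0)}+\|G\|_{\underline L^p(4B_0)}\big).$$
Here $M_0\mathcal F=|\mathcal F|$, and $C=C(d,p,p_0,C_1)$.

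Fix $2<p<p_0$ and $\sigma=\frac12$. Call $u\in H^1(B)$ a *local solution* if it vanishes on $B\setminus\Omega$ and $\operatorname{div}A\nabla u=0$ in $B\cap\Omega$. All radii below are small in terms of $\Omega$.

### Step 1: a range of scales with no new translates

We show that there is $\epsilon>0$ with the following property. If $\delta(a,b)\le2\epsilon$, $B_0$ has radius $2^b$, and $u$ is a local solution in $5B_0$, then
$$\|M_{2^{a-2}}\nabla u\|_{\underline L^p(B_0)}\le C\|\nabla u\|_{\underline L^2(5B_0)}.\tag{6.1}$$

Let $J$ be a large integer, chosen below. We may assume $b\ge a+2J+10$, since otherwise (6.1) is trivial. Put $k=a+J$ and $t=2^k$. We have $\delta_j\le2\epsilon$ for $a<j\le b$. With (3.4) and (3.5), this gives
$$e_k+\sup_{|y|\le2^b}\|\bar A_k(\cdot+y)-\bar A_k\|_\infty\le C(\epsilon+2^{-J/2}).\tag{6.2}$$

Let $2^{a+2J}\le r\le2^b$. Let $u$ be a local solution in $B(x_0,2r)$, where either $x_0\in\partial\Omega$ or $B(x_0,2r)\subset\Omega$. Normalize $\|\nabla u\|_{\underline L^2(B(x_0,2r))}=1$. Put $D=\Omega\cap B(x_0,r)$ and $A_0=\bar A_k(x_0)$. Let $\bar u\in u+H_0^1(D)$ solve $\operatorname{div}A_0\nabla\bar u=0$.

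For small $\mu>0$, take a cutoff $\zeta$ that vanishes on $D(\mu r)$ and equals $1$ on $D\setminus D(2\mu r)$. Put $\psi=\zeta\nabla\bar u$, extended by zero. Then, for some $\gamma>0$,
$$\|\nabla\bar u-\psi\|_{\underline L^2(D)}\le C\mu^\gamma,\qquad|\psi|+r|\nabla\psi|\le C_\mu,\qquad\|\psi\|_{\underline L^{p_0}(B(x_0,r/2))}\le C.$$
These follow, in order, from Meyers' estimate, interior regularity, and the constant-coefficient $W^{1,p_0}$ estimate in $C^1$ domains.

Write $\chi_k\psi$ for $\chi_k$ evaluated at $\xi=\psi(x)$, and similarly for the other fields. By (3.3),
$$A\nabla(\bar u+\chi_k\psi)=A_0\nabla\bar u+\operatorname{div}(\Phi_k\psi)+Q,$$
$$Q=(A-A_0)(\nabla\bar u-\psi)+(\bar A_k-A_0+\kappa_k)\psi+(A\chi_k-\Phi_k)\nabla\psi .$$
The fields $A_0\nabla\bar u$ and $\operatorname{div}(\Phi_k\psi)$ are divergence free. The energy estimate for $u-\bar u-\chi_k\psi\in H^1_0(D)$, together with (6.2), therefore gives
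$$\|\nabla u-(I+\nabla\chi_k)\psi\|_{\underline L^2(D)}\le\eta:=C\mu^\gamma+C_\mu(\epsilon+2^{-J/2}).$$
By (3.5), we also have the pointwise bound
$$M_t\big((I+\nabla\chi_k)\psi\big)\le C|\psi|+C_\mu2^{-J}.$$
So if $C_\mu2^{-J}\le1$, then on $B(x_0,r/2)$ the function $M_t\nabla u$ is bounded by a sum of two functions. One has $\underline L^2$ norm at most $C\eta$, and the other has $\underline L^{p_0}$ norm at most $C$. These constants do not depend on $\mu,J,\epsilon$.

Now let $B$ have radius between $100\cdot2^{a+2J}$ and $2^b$. The part of $2B$ where $M_t\nabla u\ne0$ is covered by boundedly many balls $B(x_0,r/2)$ as above, with $r$ comparable to the radius of $B$ and $B(x_0,2r)\subset3B$. Moreover, $\|\nabla u\|_{\underline L^2(3B)}\le C\|M_t\nabla u\|_{\underline L^2(4B)}$.

Choose $\mu$ first, and then $J$ and $\epsilon$, so that $C\eta<\eta_0$. The real-variable lemma then applies with $\mathcal F=M_t\nabla u$, $G=0$ and $t'=200\cdot2^{a+2J}$. Since $M_{2^{a-2}}\nabla u\le C_JM_{t'}M_t\nabla u$ pointwise, (6.1) follows.

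### Step 2: boundedly many ranges cover all scales

Summing (6.1) over a covering, we find that $\delta(a,b)\le2\epsilon$ implies
$$\|M_{2^{a-2}}\nabla u\|_{L^p(B_R)}\le C\|M_{2^b}\nabla u\|_{L^p(B_{R+6\cdot2^b})}.\tag{6.3}$$

Let $u$ be a local solution in $B_{10R}$, where $R=2^{b_1}$. Given $b_i$, let $a_i\le b_i$ be the least integer with $\delta(a_i,b_i)\le2\epsilon$, and put $b_{i+1}=a_i-2$. Stop if there is no least integer.

The intervals $[a_i-1,b_i]$ are disjoint, and $\delta(a_i-1,b_i)>2\epsilon$. By Lemma 2.1, the process stops at some $i\le1+\log_2\mathcal N(\epsilon)$. At that stage, $\delta(a,b_i)\le2\epsilon$ for all $a\le b_i$.

Compose the estimates (6.3). In the last one, let $a\to-\infty$ and use Fatou's lemma. We obtain
$$\|\nabla u\|_{\underline L^p(B_R)}\le C\mathcal N(\epsilon)^C\|\nabla u\|_{\underline L^2(B_{10R})}.\tag{6.4}$$
By a covering argument, this holds for all small $R$, and with $B_{2R}$ in place of $B_{10R}$.

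### Step 3: the source term

Let $u$ be as in Theorem C, and extend $u$ and $f$ by zero. For each small ball $B$, let $u_B\in H_0^1(4B\cap\Omega)$ solve the same equation as $u$. Then $\|\nabla u_B\|_{L^2}\le C\|f\|_{L^2(4B)}$, and $u-u_B$ is a local solution in $4B$.

By (6.4), the real-variable lemma applies with $t'=\eta=0$, $\mathcal F=|\nabla u|$, $G=|f|$, $F_B=|\nabla u_B|$ and $R_B=|\nabla(u-u_B)|$. Together with the energy estimate, it proves the theorem for every exponent in $(2,p)$. Since $p$ is arbitrary, this covers all exponents above $2$. Exponents below $2$ follow by duality, because $A^*$ has the same covering numbers. $\square$

## 7. Proof of Theorem D

Write $|f|_r=\|f\|_{\underline L^2(B_r)}$. It suffices to show that $\sup_{r\le1}|\nabla u|_r\le Ce^{C\mathcal E}|\nabla u|_2$ for solutions in $B_2$.

### Almost periods

The proof of Lemma 2.1 applies with $y$ and $z$ restricted to a coordinate axis $\mathbb R\mathbf e_i$. Taking $y=2^k\mathbf e_i$, we find lengths $\ell_{k,i}\in[2^{k-1},2^{k+1}]$ such that
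$$\rho_k:=\sum_i\rho(\ell_{k,i}\mathbf e_i)\qquad\text{satisfies}\qquad\sum_k\rho_k\le C(1+\mathcal E).$$
Let $\nabla_kw$ be the vector of difference quotients $\big(w(\cdot+\ell_{k,i}\mathbf e_i)-w\big)/\ell_{k,i}$.

Suppose vectors $q$ and $\xi\ne0$ satisfy $q\cdot\xi\ge\Lambda^{-1}|\xi|^2$ and $|q|\le\Lambda|\xi|$. Then $q=\mathbf b\xi$ for the bounded elliptic matrix
$$\mathbf b=|\xi|^{-2}\big((q\cdot\xi)I+q\otimes\xi-\xi\otimes q\big).$$
Subtracting translated equations, we see that each component $w$ of $\nabla_ku$ solves a uniformly elliptic linear equation
$$\operatorname{div}(\mathbf b\nabla w+f)=0,\qquad|f|\le C2^{-k}\rho_k|\nabla u|.\tag{7.1}$$
The function $u$ itself solves such an equation with $f=0$.

For any solution $w$ of an equation of this form, and for $2^j\le cr$,
$$|\nabla w|_r\le C\big(|\nabla_jw|_{3r}+2^jr^{-1}|\nabla w|_{3r}+|f|_{3r}\big).\tag{7.2}$$
To see this, let $\bar w(x)$ be the mean of $w$ over $x+\prod_i[0,\ell_{j,i}]$. Then $|w-\bar w|_{2r}\le C2^j|\nabla w|_{3r}$. Each $\partial_i\bar w$ is an average of translates of $(\nabla_jw)_i$. So Poincaré's inequality for $\bar w$ and Caccioppoli's inequality for $w$ give (7.2).

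### The iteration

Let $\theta$ be small and dyadic. Put $r_n=\theta^n$ and $\ell_n=2^{k_n}=\theta^{d+2}r_n$. Define
$$v_n=\nabla_{k_n}u,\qquad H_n=r_n|\nabla v_n|_{r_n},\qquad E_n=|\nabla u|_{r_n},\qquad\beta_n=\rho_{k_n}+\rho_{k_{n+1}},$$
and let $p_n$ be the mean of $v_n$ over $B_{r_n}$. Below, $r=r_{n+1}$, $K$ is a large dimensional constant, and $C$ does not depend on $\theta$.

*Decay of $H_n$.* Compare each component of $v_n$ with its $\mathbf b$-harmonic replacement in $B_{r_n}$. The De Giorgi–Nash theorem gives, for some $\alpha>0$,
$$r|\nabla v_n|_{Kr}\le Z:=C\theta^\alpha H_n+C_\theta\beta_nE_n .$$

Put $w=v_{n+1}$. Difference quotients commute, so $\nabla_{k_n}w$ and $\nabla_{k_{n+1}}v_n$ have the same components. Therefore
$$|\nabla_{k_n}w|_{9r}\le CZ/r,\qquad|\nabla_{k_n}\nabla w|_{Kr/2}\le CZ/(r\ell_{n+1}).$$
Cover $B_{9r}$ by boundedly many translates of $B_r$ by vectors in the lattice $\prod_i\ell_{k_n,i}\mathbb Z$. Telescoping along the lattice, the second bound gives
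$$|\nabla w|_{9r}\le C|\nabla w|_r+CZ/\ell_{n+1}.$$

Apply (7.2) to $w$ with $j=k_n$, at radii $r$ and $3r$. The source in (7.1) is absorbed by enlarging $C_\theta$ in $Z$. We find
$$r|\nabla w|_r\le CZ+C\frac{\ell_n^2}r|\nabla w|_{9r}\le CZ+C\frac{\ell_n^2}{r^2}\,r|\nabla w|_r+C\frac{\ell_n^2}{r\ell_{n+1}}Z .$$
Here $\ell_n/r=\theta^{d+1}$ and $\ell_n^2/(r\ell_{n+1})=\theta^d$. So for small $\theta$,
$$H_{n+1}\le\tfrac12H_n+C_\theta\beta_nE_n.\tag{7.3}$$

*Change of slope.* The component $(v_n)_i$ is the mean of $\partial_iu$ over a segment of length $\ell_{k_n,i}$ in direction $\mathbf e_i$. Hence averaging $(v_n)_i$ over segments of length $\ell_{k_{n+1},i}$ gives the same function as averaging $(v_{n+1})_i$ over segments of length $\ell_{k_n,i}$. Compare this function with $(p_n)_i$ and $(p_{n+1})_i$ on $B_{r/2}$, and use Poincaré's inequality:
$$|p_{n+1}-p_n|\le C|v_n-p_n|_r+C|v_{n+1}-p_{n+1}|_r\le C_\theta(H_n+H_{n+1}).\tag{7.4}$$

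*Energy.* Apply (7.2) to $u$ with $j=k_n$. For small $\theta$,
$$E_{n+1}\le C|v_n|_{3r}+C\theta^{d+1}\theta^{-d/2}E_n\le C_\theta(|p_n|+H_n)+\tfrac12E_n.\tag{7.5}$$

*Conclusion.* Fix $\theta$; constants may now depend on it. By (7.3) and (7.4), for large $C_2$ the quantity $Y_n=|p_n|+C_2H_n$ satisfies
$$Y_{n+1}\le Y_n+C\beta_nE_n .$$
Put $Y_n^*=E_0+\max_{i\le n}Y_i$. By (7.5), $E_n\le CY_n^*$. Hence
$$Y_{n+1}^*\le(1+C\beta_n)Y_n^* .$$
Since $Y_0^*\le C|\nabla u|_2$ and $\sum\beta_n\le C(1+\mathcal E)$, we conclude that $\sup_nE_n\le Ce^{C\mathcal E}|\nabla u|_2$. $\square$
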